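\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Sg}{{\mathcal S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle_T}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1: }{\it #2}\medskip}

\begin{document}

\title{On the long time behavior of dipolar quantum gases at arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Gross-Pitaevskii equation for a dipolar condensate in the unstable regime, which includes the focusing cubic Schr\"odinger equation. We prove that every finite energy solution either blows up in finite time or splits, up to an error vanishing in $L^2$, into a free wave and finitely many nondispersive clusters. Each cluster has a limiting mass and a limiting velocity, and it satisfies the Pohozaev identity in time average. No symmetry, smallness, decay or a priori bound on the solution is assumed. For solutions bounded in $H^1$ we show that the internal energy of a cluster is at least that of the ground state with the same mass. This gives the optimal bound on the number of clusters. Whether each cluster resolves into solitary waves is left open.
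\end{abstract}

\maketitle

\section{Introduction}

A Bose-Einstein condensate whose atoms carry a permanent dipole moment is modelled, in the absence of a trap and in suitable units, by the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\psi+\frac12\Delta\psi=\V(|\psi|^2)\psi,\qquad \V(\rho)=\lambda_1\rho+\lambda_2K\star\rho,\qquad x\in\R^3.
\end{equation}
Here $K(x)=(x_1^2+x_2^2-2x_3^2)/|x|^5$, so that $\hat K(\xi)=4\pi\xi_3^2/|\xi|^2-4\pi/3$. Following \cite{BJ} we set
$$A(u)=\|\nabla u\|_2^2,\quad B(u)=\int_{\R^3}\V(|u|^2)|u|^2dx,\quad E=\frac12A+\frac12B,\quad Q=A+\frac32B.$$
The Cauchy problem is locally well posed in $H^1$, with an existence time depending only on the norm of the datum. The mass $M=\|\psi\|_2^2$ and the energy $E(\psi)$ are conserved, see \cite{CMS}. Throughout the paper we work in the {\it unstable regime}
\begin{equation}\label{UR}
\min_{\xi\ne0}\,\big(\lambda_1+\lambda_2\hat K(\xi)\big)<0.
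\end{equation}
We allow $\lambda_2=0$, $\lambda_1<0$. Our results thus apply to the focusing cubic equation, and to our knowledge they are new also in that case. \medskip

Under \eqref{UR} standing waves exist \cite{AS}. Bellazzini and Jeanjean \cite{BJ} showed that the least energy of a standing wave of mass $c$ is the mountain pass level
$$\gamma(c)=\inf\{E(u)\ :\ \|u\|_2^2=c,\ Q(u)=0\}=\frac{\gamma(1)}{c}>0,$$
and that data with $E<\gamma(M)$ and $Q>0$ give global solutions. These solutions scatter, by \cite{DHR} for the cubic equation and by \cite{BF1} for \eqref{GP}. For blow-up when $E<\gamma(M)$ and $Q<0$ we refer to \cite{BF2} and, for general data in the cubic case, to the recent work of Yang \cite{Y}. Further results cover the level $\gamma(M)$ itself, radial data slightly above it, and special classes of data of higher energy, see \cite{DR,NS,DFH}. \medskip

At arbitrary energy the soliton resolution conjecture predicts that a global solution separates into radiation and finitely many bound states in uniform motion. The known results in this direction assume that the solution is bounded in $H^1$. For {\it radial} solutions of the cubic equation, Tao \cite{T1} obtained a decomposition into a free wave and a weakly bound state, and Liu and Soffer \cite{LS} treated general radial equations. Without symmetry, Tao \cite{T2} constructed an attractor which is compact up to translations, but only in dimension at least five. Soffer and Wu \cite{SW} identify the free wave for general data, and they localize the remaining part when the interaction is localized in space. None of these works locates the nonradiative part of a general solution of a translation invariant equation in $\R^3$. Note also that for $\lambda_2\neq0$ radial symmetry is not preserved by \eqref{GP}. \medskip

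The aim of this paper is to describe all global solutions. We denote by $D_r(x)$ the ball of center $x$ and radius $r$, and $D_r=D_r(0)$. We fix a radial $\zeta\in C_c^\infty(D_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $D_1$. We also fix a nonnegative $\vartheta\in C_c^\infty(1,2)$ of integral one and define the time average
$$\av{f}=\frac1T\int\vartheta(t/T)f(t)\,dt.$$

\begin{thm}\label{thm:main}
There exists $\gamma_0=\gamma_0(\lambda_1,\lambda_2)>0$ with the following property. Let $\psi\in C([0,\infty),H^1)$ be any solution of \eqref{GP}. Then there exist $\psi_+\in H^1$, an integer $N\ge0$, distinct velocities $v_1,\dots,v_N\in\R^3$, masses $c_1,\dots,c_N>0$ and a function $\ell(t)\to\infty$ with $\ell(t)=o(t)$, such that the functions
$$\psi_k(t,x)=\zeta\Big(\frac{x-tv_k}{\ell(t)}\Big)\psi(t,x),\qquad u_k=e^{-iv_k\cdot x}\psi_k$$
satisfy the following.
\begin{enumerate}
\item $\|\psi_k(t)\|_2^2\to c_k$, $\ M=\|\psi_+\|_2^2+\sum_kc_k$, and
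\begin{equation}\label{dec}
\lim_{t\to\infty}\Big\|\psi(t)-e^{it\frac\Delta2}\psi_+-\sum_{k=1}^N\psi_k(t)\Big\|_2=0.
\end{equation}
\item For each $k$, $\ \displaystyle\lim_{T\to\infty}\av{Q(u_k)}=0$ and $\displaystyle\liminf_{T\to\infty}\av{E(u_k)}\ge\gamma_0/c_k$.
\item The energies satisfy
\begin{equation}\label{energy}
\frac12A(\psi_+)+\frac12\sum_{k=1}^Nc_k|v_k|^2+\limsup_{T\to\infty}\sum_{k=1}^N\av{E(u_k)}\le E(\psi).
\end{equation}
\item $N=0$ if and only if $\psi$ scatters in $H^1$.
\end{enumerate}
\end{thm}

We call $\psi_k$ a {\it cluster} and $E(u_k)$ its {\it internal energy}. Point (2) says that in its rest frame a cluster satisfies, on average, the Pohozaev identity $Q=0$ of standing waves. Since $B=2Q-4E$, it also shows that $\av{\|\psi_k\|_4^4}$ stays away from zero. Thus a cluster does not disperse. \medskip

For bounded solutions we obtain the optimal value of $\gamma_0$. The mountain pass level of \cite{BJ} turns out to be the price of each cluster, whatever the total energy is.

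\begin{thm}\label{thm:sharp}
Assume in addition that $\psi\ne0$ and $\sup_{t\ge0}\|\psi(t)\|_{H^1}<\infty$. Then \eqref{dec} holds in $H^\alpha$ for every $\alpha<1$, and $\liminf_{T\to\infty}\av{E(u_k)}\ge\gamma(c_k)$ for each $k$. In particular
\begin{equation}\label{sharp}
\frac12A(\psi_+)+\sum_{k=1}^N\Big(\frac12c_k|v_k|^2+\gamma(c_k)\Big)\le E(\psi)\qquad\mbox{and}\qquad N^2\le\frac{E(\psi)}{\gamma(M)}.
\end{equation}
\end{thm}

\begin{remark}
A travelling ground state gives equality in the first inequality of \eqref{sharp}. For the cubic equation so do the $N$-solitons of \cite{CMM}, and taking equal masses and small velocities one sees that the bound on $N$ is optimal for every $N$. When $E<\gamma(M)$ we get $N=0$ and recover the scattering theorems of \cite{DHR,BF1}, which are not used in the proof. When $E<4\gamma(M)$ there is at most one cluster.
\end{remark}

For data of finite variance the decomposition holds on average in the energy space, again without any a priori bound.

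\begin{thm}\label{thm:var}
In Theorem \ref{thm:main} assume that $|x|\psi(0)\in L^2$. Then the upper limit in \eqref{energy} is a limit, equality holds in \eqref{energy}, and
$$\lim_{T\to\infty}\Big\langle\big\|\psi-e^{it\frac\Delta2}\psi_+-\sum_k\psi_k\big\|_{H^1}^2\Big\rangle_T=0.$$
\end{thm}

\begin{remark}
These theorems establish the picture predicted by soliton resolution at the scale $|x|\sim t$. They do not prove the conjecture. We do not show that a cluster converges to a sum of solitary waves, nor that all its mass remains in finitely many bounded regions. We also do not know whether every global solution is bounded in $H^1$.
\end{remark}

The proofs rest on two results. The first one is the existence of an asymptotic distribution of velocities.

\begin{thm}\label{thm:vel}
Let $\psi\in C([0,\infty),H^1)$ solve \eqref{GP}. Then
\begin{equation}\label{Lambda}
\Lambda:=\sup_{t\ge0}\int_t^{t+1}A(\psi(t'))\,dt'<\infty,
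\end{equation}
and the measures $\nu_t=t^3|\psi(t,ty)|^2dy$ converge narrowly, as $t\to\infty$, to a measure $\nu$ of mass $M$.
\end{thm}

In linear many-body scattering such a statement is proved with a convex weight which is flattened where particles interact, see Graf \cite{Gr} and Derezi\'nski \cite{De}. For \eqref{GP} the places and the scales at which the nonlinearity acts are unknown. We flatten the weight by composing it with a map that depends on the solution. This map is built from the virial multiplier which Yang \cite{Y} and Liu and Yang \cite{LY} introduced to prove blow-up: the slope-constrained projection and the logarithmic averaging of Section \ref{sec:vel} are theirs. We modify the averaging so that the error becomes $(t\log^2t)^{-1}$, which is integrable in time. \medskip

The bound \eqref{Lambda} leaves room for arbitrarily large values of $A(\psi(t))$. The second result shows that these cannot affect a region where the solution is small.

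\begin{prop}\label{prop:eps}
There exist $\varepsilon_0,C>0$, depending only on $\lambda_1,\lambda_2$, such that the following holds. Let $I$ be a compact interval of length at most one and $t_0\in I$. Let $W\in C(I,L^2\cap L^4\cap H^1_{loc})$ solve $i\partial_tW+\frac12\Delta W=\kappa(t)\V(|W|^2)W$, with $\kappa$ continuous and $0\le\kappa\le1$. If $\sup_I\|W\|_2\le\varepsilon_0$ and
$$\varepsilon^2:=\|W(t_0)\|_{L^2(D_5)}\|W(t_0)\|_{H^1(D_5)}+\int_I\|\nabla W\|^2_{L^2(D_5)}dt\le\varepsilon_0^2,$$
then $\|W\|_{L^8(I,L^4(D_1))}\le C\varepsilon$.
\end{prop}

The statement is reminiscent of \cite{CKN}. The use of Kato smoothing to turn a space-time bound on the gradient into a local $\dot H^{1/2}$ bound goes back to Rapha\"el \cite{R}. Here $\dot H^{1/2}$ is the critical space, and the cut-offs can only be handled near a well chosen sphere. \medskip

Section \ref{sec:pre} collects identities and linear estimates. Theorem \ref{thm:vel} and Proposition \ref{prop:eps} are proved next, and then Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:var}. A pointwise estimate on the dipolar field is postponed to the Appendix.

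\section{Local conservation laws and linear estimates}\label{sec:pre}

For a density $\rho$ let $Z=\nabla\partial_3\Delta^{-1}\rho$ and $\T\rho=(\rho,Z)$. Then $\V(\rho)=(\lambda_1-\frac43\pi\lambda_2)\rho+4\pi\lambda_2Z_3$. Each component of $\T$ is a multiple of the identity plus a singular integral whose kernel is homogeneous of degree $-3$ and has zero mean on spheres. Hence $\T$ is bounded on $L^p$ for $1<p<\infty$. If $\Omega'$ contains the $d$-neighborhood of $\Omega$, then also
\begin{equation}\label{loc}
\|\T f\|_{L^2(\Omega)}\le C\|f\|_{L^2(\Omega')}+Cd^{-3/2}\|f\|_1.
\end{equation}
We define the stress tensor, a quadratic function of $\T\rho$, by
$$\sigma_{ab}(\rho)=\frac12\Big(\lambda_1-\frac43\pi\lambda_2\Big)\rho^2\delta_{ab}+4\pi\lambda_2\Big(\rho Z_a\delta_{b3}-Z_aZ_b+\frac12|Z|^2\delta_{ab}\Big).$$
Let $\rho=|u|^2$ with $u\in H^1$, so that $\T\rho\in L^3\cap W^{1,3/2}$. We have $\operatorname{curl}Z=0$, $\dv Z=\partial_3\rho$ and $\int|Z|^2=\int\rho Z_3$. Summing over repeated indices, it follows that
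\begin{equation}\label{trace}
\partial_b\sigma_{ab}=\rho\,\partial_a\V(\rho),\qquad\int_{\R^3}\tr\sigma\,dx=\frac32B(u).
\end{equation}
For a solution $\psi$ we set $\rho=|\psi|^2$ and $j=\operatorname{Im}(\bar\psi\nabla\psi)$. Mollifying \eqref{GP} and passing to the limit gives, in the sense of distributions,
\begin{equation}\label{laws}
\partial_t\rho+\dv j=0,\qquad\partial_tj_a+\partial_b\Big(\operatorname{Re}(\partial_a\psi\,\partial_b\bar\psi)-\frac14\partial_{ab}\rho+\sigma_{ab}\Big)=0.
\end{equation}
We write $P=\nabla-ix/t$. Let $\Phi$ be either in $C_c^\infty(\R^3)$, or a smooth function of one coordinate $\omega\cdot y$ whose second derivative has compact support. With $y=x/t$ define
$$G_\Phi(t)=\int_{\R^3}\big(\Phi(y)-y\cdot\nabla\Phi(y)\big)\rho+\nabla\Phi(y)\cdot j\ dx.$$
From \eqref{laws} we get $G_\Phi=\frac{d}{dt}\big(t\int\Phi\,d\nu_t\big)$ if $\Phi\in C_c^\infty$ or if $\psi$ has finite variance. In all cases
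\begin{equation}\label{Graf}
t\,G_\Phi'(t)=\int_{\R^3}\partial_{ab}\Phi(y)\big(\operatorname{Re}(P_a\psi\,\overline{P_b\psi})+\sigma_{ab}\big)-\frac1{4t^2}\Delta^2\Phi(y)\rho\ dx.
\end{equation}

Since the symbol in \eqref{UR} may change sign, $\int|\sigma|$ is not bounded by a multiple of $A+|E|$. We use instead the following estimate, proved in the Appendix.

\begin{lem}\label{lem:Hed}
Let $u\in H^1$, $\rho=|u|^2$ and $\beta(x)=\sup_{r>0}r^{-1}\int_{D_r(x)}\rho$. Then for every $\theta>0$
$$\int_{\{\beta\le\theta\}}|\T\rho|^2dx\le C\theta A(u).$$
\end{lem}

Besides the Strichartz estimates, endpoint included \cite{KT}, we need the dual form of the Kato smoothing estimate, see \cite{BK},
\begin{equation}\label{Kato}
\Big\|\int e^{-it\frac\Delta2}F(t)\,dt\Big\|_{\dot H^{1/2}}\le C\|(1+|x|)F\|_{L^2L^2}.
\end{equation}
Suppose that $i\partial_tw+\frac12\Delta w=F_1+F_2$ on an interval containing $t_0$, and that $F_1$ is supported in a fixed ball of radius $d$. Then
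\begin{equation}\label{lin}
\|w\|_{L^8L^4}\le C\big(\|w(t_0)\|_{\dot H^{1/2}}+d^{1/2}\|F_1\|_{L^2L^2}+\|F_2\|_{L^{8/3}L^{4/3}}\big).
\end{equation}
The first term comes from the Strichartz and Sobolev inequalities. The second then follows from \eqref{Kato}, the Christ-Kiselev lemma \cite{CK} and scaling. The third follows from the $L^{4/3}\to L^4$ dispersive estimate and the Hardy-Littlewood-Sobolev inequality.

\section{Proof of Theorem \ref{thm:vel}}\label{sec:vel}

Let $\psi\ne0$ be an $H^1$ solution on some time interval. Fix a unit vector $\omega$ and let $z=\omega\cdot x$. We denote by $n,J,e,\varsigma$ the functions of $(t,z)$ obtained by integrating
$$\rho,\qquad\omega\cdot j,\qquad|\omega\cdot\nabla\psi|^2,\qquad\sigma_{ab}\omega_a\omega_b$$
over the plane $\{\omega\cdot x=z\}$. Then $n,J,n_z$ are continuous in time with values in $L^1\cap L^2$, and $e,\varsigma$ with values in $L^1$. For $y\in\R$, the integral of $|\omega\cdot\nabla\psi-iy\psi|^2$ over the same plane is $e_y:=e-2yJ+y^2n$. The Cauchy-Schwarz inequality gives
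\begin{equation}\label{nz}
n_z^2\le4n\,e_y\qquad\mbox{for all }y\in\R.
\end{equation}
In particular $\|(\sqrt n)_z\|_2^2\le A(\psi)$.

Let $p,q$ be bounded functions of $(t,z)$, locally Lipschitz in $t$ for the $L^2$ distance, with $p_z,q_z$ bounded and $\|p_{zz}\|_2$ locally bounded in $t$. Then $\int(qn+pJ)\,dz$ is locally Lipschitz and, for a.e. $t$,
\begin{equation}\label{prod}
\frac d{dt}\int(qn+pJ)\,dz=\int q_tn+p_tJ+q_zJ+p_z(e+\varsigma)+\frac14p_{zz}n_z\ dz.
\end{equation}
For time independent $p,q$ this is \eqref{laws}. The general case follows by splitting the difference quotient. \medskip

Set $F(z)=\int_{-\infty}^zn$ and
$$h(z)=\sup_{r>0,\ \pm}\ \frac2{r^2}\int_0^r(r-r')\,n(z\pm r')\,dr'.$$
We use the following one-dimensional facts from \cite[Lemmas 2.1 and 2.2]{LY} and their proofs, see also \cite[Section 2]{Y}. They hold whenever $0\neq\sqrt n\in H^1(\R)$.

\begin{lem}[\cite{Y,LY}]\label{lem:Y}
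The function $h$ is continuous and positive, it tends to zero at infinity, $h\ge n$, and $h\in H^1_{loc}$ with $\int h_z^2/h\le C\|(\sqrt n)_z\|_2^2$. For $\theta>0$ let $g_\theta$ be the $L^2$ projection of $F/\theta$ on the convex set $\{g\in F/\theta+L^2:\ g_z\le1\}$. Then $g_\theta$ is Lipschitz, $0\le g_\theta\le M/\theta$, and a.e.
$$\partial_zg_\theta=1\ \mbox{ on }\{h>\theta\},\qquad\partial_zg_\theta=n/\theta\ \mbox{ on }\{h\le\theta\}.$$
The function $d_\theta(z)=\int_{-\infty}^z(g_\theta-F/\theta)$ is nonnegative and vanishes exactly on $\{h\le\theta\}$.
\end{lem}

Here $d_\theta$ is the gap between a primitive of $F/\theta-z$ and its least concave majorant. Let $\mathcal E_\theta$ be the operator which replaces a function by its mean on each component of $\{h>\theta\}$ and leaves it unchanged elsewhere.

\begin{lem}\label{lem:time}
The function $g_\theta$ is locally Lipschitz in $t$ for the $L^2$ distance and, for a.e. $t$,
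$$\theta\,\partial_zg_\theta=\mathcal E_\theta n,\qquad\theta\,\partial_tg_\theta=-\mathcal E_\theta J.$$
\end{lem}

\begin{proof}
At the endpoints of a component $d_\theta$ is minimal, so $g_\theta=F/\theta$ there. Hence the mean of $n$ on the component is $\theta$, which is the first identity.

Since $F_t=-J$ is continuous in $L^2$, the convex set in Lemma \ref{lem:Y} does not depend on $t$. Projections are contractions, so $g_\theta$ is locally Lipschitz in $t$. Fix a time where it is differentiable. The function $h$ is continuous in $(t,z)$, and tends to zero as $|z|\to\infty$ locally uniformly in $t$. Thus $\partial_td_\theta=\int_{-\infty}^z(\partial_tg_\theta+J/\theta)$ exists for every $z$. It vanishes on $\{h\le\theta\}$, where $d_\theta$ is minimal. So $\partial_tg_\theta+J/\theta$ is zero a.e. on $\{h\le\theta\}$ and has zero mean on each component. On a compact subinterval of a component, $\partial_zg_\theta=1$ at all nearby times. Hence $\partial_tg_\theta$ is constant on the component.
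\end{proof}

Given $\theta_1\in(0,1]$ and $L\ge1$, we put $\theta(\tau)=\theta_1e^{-L\tau}$, $\theta_0=\theta(1)$ and
$$g=\int_0^1g_{\theta(\tau)}\,2\tau\,d\tau,\qquad w=1-g_z.$$
Then $0\le g\le M/\theta_0$ and $0\le w\le1$. The weight $2\tau$ is responsible for the power $L^{-2}$ in the next lemma.

\begin{lem}\label{lem:w}
The norm $\|w_z\|_2$ is locally bounded in $t$. If $\varphi(z)\ge0$ and $y(z)$ are such that $\varphi(1+y^2)$ is bounded, then
$$\int\varphi\Big(w\,(e_y+\varsigma)+\frac14w_zn_z\Big)dz\ge-C\|\varphi\|_\infty\big(\theta_1+L^{-2}\big)A(\psi),$$
where $C$ depends only on $\lambda_1,\lambda_2$.
\end{lem}

\begin{proof}
Let $\tau_h=\min\{1,L^{-1}\log_+(\theta_1/h)\}$. By Lemma \ref{lem:Y},
$$w=\int_0^{\tau_h}\Big(1-\frac n{\theta(\tau)}\Big)2\tau\,d\tau.$$
Since $\tau_h$ varies only where $\theta_0\le h\le\theta_1$, the first claim follows. For $0<\tau<\tau_h$ we have $\theta(\tau)\ge he^{L(\tau_h-\tau)}$, so that $\int_0^{\tau_h}2\tau\,\theta(\tau)^{-1}d\tau\le2\tau_h/(Lh)$. As $n\le h$, this gives $w\ge\tau_h^2-2\tau_h/L$, and therefore $\tau_h\le\sqrt w+2/L$. It also gives
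$$|w_z|\le\frac{2\tau_h}L\,\frac{\Gamma}{\sqrt h},\qquad\mbox{where}\quad\Gamma=\frac{|h_z|+|n_z|}{\sqrt h},\quad\|\Gamma\|_2^2\le CA(\psi).$$
By \eqref{nz}, $|n_z|/\sqrt h\le\min\{2\sqrt{e_y},\Gamma\}$. Thus
$$\frac14|w_zn_z|\le\frac1L\sqrt{we_y}\,\Gamma+\frac{\Gamma^2}{L^2}\le we_y+\frac{2\Gamma^2}{L^2}.$$
Finally $w=0$ on $\{h\ge\theta_1\}$. Moreover $\int_{z-r}^{z+r}n\le4rh(z)$, which implies $\beta(x)\le4h(\omega\cdot x)$. Lemma \ref{lem:Hed} then gives $\int w|\varsigma|\le C\theta_1A(\psi)$.
\end{proof}

A first consequence is the analogue for \eqref{GP} of the virial inequality of \cite{Y}.

\begin{lem}\label{lem:vir}
For each $\eta>0$ there is $C_\eta$ such that, for every $H^1$ solution $\psi$, some locally Lipschitz function $\mathcal I(t)$ satisfies
$$\mathcal I'\le Q(\psi)+\eta A(\psi),\qquad|\mathcal I|\le C_\eta M^{3/2}A(\psi)^{1/2}.$$
\end{lem}

\begin{proof}
Take $p=g$ and $q=0$ in \eqref{prod}. By Lemma \ref{lem:time}, $\int g_tJ\le0$. Lemma \ref{lem:w} with $\varphi=1$, $y=0$ yields
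$$\frac d{dt}\int gJ\,dz\le\int(e+\varsigma)\,dz+C(\theta_1+L^{-2})A(\psi).$$
We let $\mathcal I$ be the sum of $\int gJ$ over the three coordinate directions, use \eqref{trace}, and choose $\theta_1$ small and $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vel}]
Constants may now depend on $\psi$, and $A(t)$ stands for $A(\psi(t))$.

\step{1}{The bound \eqref{Lambda} holds and $(\nu_t)_{t\ge1}$ is tight.}

Since $Q=3E-A/2$, Lemma \ref{lem:vir} with $\eta=1/4$ gives
$$\mathcal I'\le3E-\frac14A\le3|E|-C^{-1}\mathcal I^2.$$
So $\mathcal I$ is bounded from above. It is also bounded from below by $-(3C|E|)^{1/2}$, since otherwise it would reach $-\infty$ in finite time. Integrating the first inequality we get \eqref{Lambda}. Next we test the first law in \eqref{laws} on $[0,t]$ with the fixed function $1-\zeta(x/(Rt))$. By \eqref{Lambda},
$$\nu_t(\{|y|>2R\})\le\int_{|x|>R}\rho(0)\,dx+\frac CR\qquad\mbox{for }t\ge1.$$

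\step{2}{Let $\Phi$ be a smooth convex function of $\omega\cdot y$ with $\Phi''\in C_c^\infty(\R)$. For $T$ large and $T\le t\le t'\le4T$,}
\begin{equation}\label{mono}
G_\Phi(t')-G_\Phi(t)\ge-\frac C{\log^2T}-\frac C{\sqrt T}\big(1+A(t)+A(t')\big).
\end{equation}

Take $\theta_1=T^{-1/4}$ and $L=\frac14\log T$, so that $\theta_0=T^{-1/2}$. We replace $z/t$ by
$$y(t,z)=\frac{z-g(t,z)}t$$
and set $\tilde G=\int(qn+pJ)\,dz$, with $p=\Phi'(y)$ and $q=\Phi(y)-y\Phi'(y)$. These are bounded Lipschitz functions of $y$, so $|\tilde G-G_\Phi|\le CT^{-1/2}(1+A)$. We have $ty_z=w$ and $ty_t=-g_t-y$. Hence \eqref{prod} becomes
\begin{align*}
t\,\tilde G'={}&\int\Phi''(y)\Big(w(e_y+\varsigma)+\frac14w_zn_z\Big)dz+\frac1{4t}\int\Phi'''(y)w^2n_z\,dz\\
&+\int\Phi''(y)(-g_t-yg_z)(J-yn)\,dz.
\end{align*}
The first integral is bounded from below by Lemma \ref{lem:w}. The second is $O((1+A)/T)$. By Lemma \ref{lem:time}, the third is an average over $\theta\in[\theta_0,\theta_1]$ of
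\begin{equation}\label{third}
\frac1\theta\int\Phi''(y)(\mathcal E_\theta J-y\,\mathcal E_\theta n)(J-yn)\,dz.
\end{equation}
On $\{h\le\theta\}$ the integrand is nonnegative. On a component $\mathcal C$ of $\{h>\theta\}$ the integral would be nonnegative if $y$ were constant, and $y$ varies by at most $|\mathcal C|/t$ there. Since $\Phi''$ has compact support, freezing $y$ changes the integral over $\mathcal C$ by at most $Ct^{-1}\big(\int_{\mathcal C}(|J|+n)\big)^2$. So \eqref{third} is at least $-C(1+A)/(\theta_0T)$. Altogether
$$t\,\tilde G'\ge-\frac{C}{\log^2T}(1+A),$$
and \eqref{mono} follows from \eqref{Lambda}.

\step{3}{Conclusion.}

Choose $t_m\in[2^m,2^m+1]$ with $A(t_m)\le\Lambda$. The sequence $G_\Phi(t_m)$ is bounded, and $G_\Phi(t_{m+1})\ge G_\Phi(t_m)-Cm^{-2}$ by \eqref{mono}. Hence it has a limit $G_\infty$. Using \eqref{mono} on $[t_m,t]$ and on $[t,t_{m+1}]$ we find
$$|G_\Phi(t)-G_\infty|\le o(1)+Ct^{-1/2}A(t).$$
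Therefore $t^{-1}\int_1^tG_\Phi\to G_\infty$. Any $f\in C_c^\infty(\R)$ is the difference of two such functions $\Phi$, and $G_f$ is the derivative of $t\int f(\omega\cdot y)\,d\nu_t$. It follows that $\int f(\omega\cdot y)\,d\nu_t$ converges, for all $f$ and $\omega$. All the limit points of the tight family $(\nu_t)$ thus have the same one-dimensional projections. They have the same Fourier transform, and so they coincide.
\end{proof}

\section{Proof of Proposition \ref{prop:eps}}

By time reversal we may assume that $t_0$ is the left endpoint of $I$. Let $\chi\in C_c^\infty(D_5)$ be equal to one on $D_4$. The local conservation of mass gives $|\frac d{dt}\|\chi W\|_2|\le C\|\nabla W\|_{L^2(D_5)}$. Together with interpolation and the Sobolev inequality this yields
\begin{equation}\label{start}
\sup_I\|W\|_{L^2(D_4)}+\|\chi W(t_0)\|_{\dot H^{1/2}}+\|W(t_0)\|_{L^3(D_4)}\le C\varepsilon.
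\end{equation}

\step{1}{Choice of a sphere.}

Consider the image under $(t,x)\mapsto|x|$ of the measure $|\nabla W|^2dx\,dt$ on $I\times D_5$. By the weak type inequality for its maximal function, there is $R\in[3/2,2]$ such that
\begin{equation}\label{sphere}
\int_I\int_{D_r(x_0)\cap D_5}|\nabla W|^2dx\,dt\le C\varepsilon^2r\qquad\mbox{whenever }|x_0|=R,\ r>0.
\end{equation}

\step{2}{The mass does not concentrate on this sphere:}
\begin{equation}\label{morrey}
\sup_I\int_{D_r(x_0)\cap D_4}|W|^2dx\le C\varepsilon^2r\qquad\mbox{whenever }|x_0|=R,\ r>0.
\end{equation}

Let $m_r(t)=\int\zeta((x-x_0)/r)^2|W|^2dx$. By \eqref{start} it suffices to prove that $m_r\le\Theta\varepsilon^2r$ on $I$ for $r=8^{-l}$, $l\ge0$, where $\Theta$ is a large constant. This holds for $l=0$. Assume that it holds for $8r\le1$, and let $a(t)=\|\nabla W(t)\|^2_{L^2(D_{8r}(x_0))}$. Comparing $W$ with its mean on $D_{8r}(x_0)$, the Poincar\'e inequality gives
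$$m_r\le\frac1{32}m_{8r}+Cr^2a\le\frac14\Theta\varepsilon^2r+Cr^2a.$$
At any time when $m_r\ge\frac12\Theta\varepsilon^2r$ we therefore have $m_r\le Cr^2a$, and then
$$|m_r'|\le Cr^{-1}m_r^{1/2}a^{1/2}\le Ca.$$
Also $m_r(t_0)\le C\varepsilon^2r$ by \eqref{start} and H\"older's inequality. Using \eqref{sphere} we get $m_r\le\frac12\Theta\varepsilon^2r+C\varepsilon^2r$ on $I$, with $C$ independent of $\Theta$. This closes the induction.

\step{3}{Conclusion.}

For $x\in D_R$ let $d=d(x)=(R-|x|)/8$. For $t\in I$ define
$$X(t)=\sup\big\{\|W\|_{L^8(I',L^4(D_d(x)))}\ :\ x\in D_R,\ I'\subset[t_0,t],\ |I'|\le d^2\big\},$$
where $I'$ is an interval. Since $W\in C(I,L^4)$, the function $X$ is continuous and $X(t_0)=0$. Fix $x$ and $I'$ as above and let $w=\zeta_dW$, where $\zeta_d=\zeta((\cdot-x)/d)$. For $r\ge d$ the ball $D_r(x)$ lies in a ball of radius $9r$ centered on the sphere. So \eqref{sphere} and \eqref{morrey} hold for $D_r(x)$.

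We claim that there is a time $t_1\ge t_0$, preceding $I'$ by at most $d^2$, such that $\|w(t_1)\|_{\dot H^{1/2}}\le C\varepsilon$. If $I'$ starts before $t_0+d^2$ we take $t_1=t_0$ and use \eqref{start}. Indeed multiplication by $\zeta_d$ is bounded, uniformly in $d$, on $L^2$ and on $\dot H^1$, hence on $\dot H^{1/2}$. Otherwise \eqref{sphere} provides $t_1$ with $\|\nabla W(t_1)\|^2_{L^2(D_{2d}(x))}\le C\varepsilon^2/d$. Then \eqref{morrey} gives $\|w(t_1)\|_2\|\nabla w(t_1)\|_2\le C\varepsilon^2$, and the claim follows.

Let $I''$ be the interval from $t_1$ to the end of $I'$, so that $|I''|\le2d^2$. The function $d(\cdot)$ is comparable to $d$ on $D_{4d}(x)$, and a covering argument gives $\|W\|_{L^8(I'',L^4(D_{4d}(x)))}\le CX(t)$. We apply \eqref{lin} to $w$ on $I''$, with
$$F_1=\nabla\zeta_d\cdot\nabla W+\frac12W\Delta\zeta_d,\qquad F_2=\kappa\V(|W|^2)w.$$
By \eqref{sphere} and \eqref{morrey}, $d\,\|F_1\|^2_{L^2L^2}\le C\varepsilon^2$. The mass outside $D_{4d}(x)$ creates on $D_{2d}(x)$ a potential bounded by $C\varepsilon_0^2d^{-2}$. This follows by summing \eqref{morrey} over dyadic shells and using $\|W\|_2\le\varepsilon_0$ outside $D_4$. Hence
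$$\|\V(|W|^2)\|_{L^4(I'',L^2(D_{2d}(x)))}\le C\big(X(t)^2+\varepsilon_0^2\big).$$
H\"older's inequality now gives $X\le C\varepsilon+C(X^2+\varepsilon_0^2)X$. If $\varepsilon_0$ is small, continuity implies $X\le C\varepsilon$ on $I$. Since $d\ge1/16$ on $D_1$, a last covering ends the proof. \qed

\section{Proof of Theorem \ref{thm:main}}

Let $\Lambda$ and $\nu$ be given by Theorem \ref{thm:vel}. We say that $v\in\R^3$ is {\it regular} if, for some $r>0$,
$$\sup_{T\ge1}\int_T^{2T}\|\psi(t)\|^8_{L^4(tD_r(v))}dt<\infty.$$
Let $\Sg$ be the set of velocities which are not regular, and $\Omega_\delta=\{y:\ \dist(y,\Sg)\ge\delta\}$. If $\Sg$ is empty then $\Omega_\delta=\R^3$. We divide the proof into seven steps.

\step{1}{The set $\Sg$ consists of finitely many atoms of $\nu$. For every $\delta>0$ and $T\ge1$,}
\begin{equation}\label{out}
\int_T^{2T}\|\T\rho\|^2_{L^2(t\Omega_\delta)}dt\le C_\delta\sqrt T.
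\end{equation}

Fix $c_*>0$ with $2c_*(\Lambda+1)\le\varepsilon_0^4/4$. Let $\Sg_0$ be the finite set of atoms of $\nu$ of mass at least $c_*$. Given $\delta>0$, there is $r\in(0,\delta/8)$ such that $\nu_t(D_{5r}(v))\le2c_*$ for all large $t$ and all $v$ with $\dist(v,\Sg_0)\ge\delta/2$. Otherwise, by tightness, $\nu$ would have an atom of mass at least $2c_*$ outside $\Sg_0$.

Let $I\subset[T,2T]$ be an interval of length $\eta T$, with $\eta$ small and $T$ large. Pick $t_0\in I$ with $A(t_0)\le\Lambda$ and set $R=rt_0$. For each $x_0\in R\,\mathbb Z^3$ with $\dist(x_0/t_0,\Sg_0)\ge\delta/2$, consider $W(\tau,x)=R\psi(R^2\tau,x_0+Rx)$ on $R^{-2}I$. Its mass is $M/R$, and the quantity $\varepsilon=\varepsilon(x_0)$ of Proposition \ref{prop:eps} satisfies
$$\varepsilon(x_0)^2\le\sqrt{2c_*(\Lambda+1)}+\frac{2\Lambda\eta}r\le\varepsilon_0^2,\qquad\sum_{x_0}\varepsilon(x_0)^2\le C.$$
The second bound holds because the balls $D_{5R}(x_0)$ have bounded overlap. If $\eta$ is small, the balls $D_R(x_0)$ cover the set $O_t=\{x:\ \dist(x/t,\Sg_0)\ge\delta\}$ for all $t\in I$. The $L^8L^4$ norm is scale invariant, so by Proposition \ref{prop:eps} and Minkowski's inequality
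$$\Big(\int_I\|\psi\|^8_{L^4(O_t)}dt\Big)^{1/2}\le\sum_{x_0}\|\psi\|^4_{L^8(I,L^4(D_R(x_0)))}\le C\sum_{x_0}\varepsilon(x_0)^4\le C.$$
A bounded number of such intervals cover $[T,2T]$. Thus $\Sg\subset\Sg_0$. Adding the bounds near the regular points of $\Sg_0$, we find that $\int_T^{2T}\|\psi\|^8_{L^4(t\Omega_\delta)}dt\le C_\delta$. Now \eqref{out} follows from \eqref{loc} and the Cauchy-Schwarz inequality.

From now on we write $\Sg=\{v_1,\dots,v_N\}$ and $c_k=\nu(\{v_k\})>0$.

\step{2}{For every compact set $\Omega$ disjoint from $\Sg$,}
\begin{equation}\label{prop}
\int_1^\infty\|P\psi\|^2_{L^2(t\Omega)}\frac{dt}t<\infty.
\end{equation}

Let $v\notin\Sg$ and let $\omega$ be a unit vector with $\omega\cdot v\ne\omega\cdot v_k$ for all $k$. Take a convex function $\Phi$ of $\omega\cdot y$ such that $\Phi''\in C_c^\infty$ is positive at $\omega\cdot v$ and vanishes near each $\omega\cdot v_k$. We divide \eqref{Graf} by $t$ and integrate. The term containing $\sigma$ is integrable by \eqref{out}, and so is the last term. Moreover $G_\Phi$ is bounded along the times where $A\le\Lambda$. This proves \eqref{prop} for $\omega\cdot P\psi$ in a neighborhood of $v$. We conclude by using three independent directions $\omega$ and the compactness of $\Omega$.

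\step{3}{Decay of the potential away from $\Sg$.}

We make the pseudo-conformal change of variables
$$\psi(t,x)=t^{-3/2}e^{i|x|^2/(2t)}U(s,y),\qquad s=-1/t\in[-1,0),\quad y=x/t.$$
Then $\nu_t=|U(s)|^2dy$ and
$$i\partial_sU+\frac12\Delta U=\mathcal WU,\qquad\mathcal W=|s|\V(|U|^2).$$
We have $\|\nabla U\|_{L^2(\Omega)}=t\|P\psi\|_{L^2(t\Omega)}$, so \eqref{prop} reads $\int|s|\,\|\nabla U\|^2_{L^2(\Omega)}ds<\infty$. The $L^8L^4$ norms of $\psi$ and of $|s|^{1/2}U$ on corresponding sets are equal. Let $I_m=[-2^{-m},-2^{-m-1}]$. We claim that, for every compact $\Omega$ disjoint from $\Sg$,
\begin{equation}\label{ell4}
\sum_m\big\||s|^{1/2}U\big\|^4_{L^8(I_m,L^4(\Omega))}+\sum_m\|\mathcal W\|^2_{L^4(I_m,L^2(\Omega))}<\infty.
\end{equation}
Let the closure of $D_{5r}(v)$ be disjoint from $\Sg$. The numbers
$$\alpha_m=2^{-m}+\int_{I_m}|s|\,\|\nabla U\|^2_{L^2(D_{5r}(v))}ds$$
are summable, and there is $s_m\in I_m$ with $2^{-m}\|\nabla U(s_m)\|_{L^2(D_{5r}(v))}\le C\alpha_m^{1/2}$. For large $m$ we apply Proposition \ref{prop:eps} to $W(\tau,x)=r2^{-m/2}U(r^2\tau,v+rx)$ on $r^{-2}I_m$, with $\kappa=2^m|s|$ and $t_0=s_m/r^2$. Here $\varepsilon^2\le C\alpha_m^{1/2}$, and so $\||s|^{1/2}U\|^4_{L^8(I_m,L^4(D_r(v)))}\le C\alpha_m$. By compactness the first sum in \eqref{ell4} is finite. The second is then finite by \eqref{loc}.

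\step{4}{For every $\chi\in C_c^\infty(\R^3\setminus\Sg)$, the function $\chi U(s)$ converges in $L^2$ as $s\to0$.}

We have $(i\partial_s+\frac12\Delta)(\chi U)=\mathcal W\chi U+F$, where
\begin{equation}\label{F}
F=\nabla\chi\cdot\nabla U+\frac12U\Delta\chi=\dv(U\nabla\chi)-\frac12U\Delta\chi.
\end{equation}
By Step 2, $|s|^{1/2}F\in L^2L^2$. In particular $\|F\|_{L^1(I_m,L^2)}$ is bounded. On $I_m$ the Strichartz and H\"older inequalities give
$$\|\chi U\|_{L^4L^3}\le C+C\|\mathcal W\chi U\|_{L^2L^{6/5}},\qquad\|\mathcal W\chi U\|_{L^2L^{6/5}}\le\|\mathcal W\|_{L^4L^2(\operatorname{supp}\chi)}\|\chi U\|_{L^4L^3}.$$
By \eqref{ell4}, $\|\chi U\|_{L^4(I_m,L^3)}$ is bounded and $\mathcal W\chi U\in L^2([-1,0),L^{6/5})$. The equation then shows that $\chi U(s)$ has a weak limit. It remains to prove compactness.

Let $\Pi_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood-Paley projections on frequencies $|\xi|\sim\lambda$. By Littlewood-Paley theory, and since $F$ has compact support, the numbers
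$$b_\lambda(\chi)=\|\Pi_\lambda(\chi U)(-1)\|_2+\|\Pi_\lambda(\mathcal W\chi U)\|_{L^2L^{6/5}}+\big\||s|^{1/2}(1+|y|)\Pi_\lambda F\big\|_{L^2L^2}$$
are square summable. On $[-1,-1/\lambda]$ we have $\lambda^{-1/2}\le|s|^{1/2}$. So the Duhamel formula, the Strichartz estimate and \eqref{Kato} give $\|\Pi_\lambda(\chi U)(s)\|_2\le Cb_\lambda(\chi)$ there. For $-1/\lambda<s<0$ we get
\begin{equation}\label{log}
\|\Pi_\lambda(\chi U)(s)\|_2\le Cb_\lambda(\chi)+\int_{-1/\lambda}^s\|\Pi_\lambda F\|_2\,ds'\le Cb_\lambda(\chi)\Big(1+\log\frac1{\lambda|s|}\Big)^{1/2}.
\end{equation}
To remove the logarithm we apply \eqref{log} with $\partial_a\chi$ and $\Delta\chi$ in place of $\chi$, and we use the second expression in \eqref{F}. With $\tilde b_\lambda=b_\lambda(\Delta\chi)+\sum_ab_\lambda(\partial_a\chi)$ this gives
$$\int_{-1/\lambda}^0\|\Pi_\lambda F\|_2\,ds\le C\tilde b_\lambda\,\lambda\int_{-1/\lambda}^0\Big(1+\log\frac1{\lambda|s|}\Big)^{1/2}ds\le C\tilde b_\lambda.$$
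Hence $\sup_s\|\Pi_\lambda(\chi U)(s)\|_2$ is square summable in $\lambda$. As $\chi$ has compact support, the family $\chi U(s)$ is precompact in $L^2$, and it converges.

\step{5}{Definition of the clusters and the Pohozaev identity.}

By Step 4 and tightness there is $U_0\in L^2$ such that $U(s)\to U_0$ in $L^2(\Omega_\delta)$ for every $\delta>0$. In particular
\begin{equation}\label{nu}
\nu=|U_0|^2dy+\sum_kc_k\delta_{v_k}.
\end{equation}
We define $\psi_+$ by $U_0=(2\pi i)^{-3/2}\hat\psi_+$, where $\hat f(\xi)=\int fe^{-ix\cdot\xi}dx$. Recall that for any $f\in L^2$
\begin{equation}\label{free}
\big\|e^{it\frac\Delta2}f-(2\pi it)^{-3/2}e^{i|x|^2/(2t)}\hat f(x/t)\big\|_2\to0.
\end{equation}
For functions of time we write $f_1\approx f_2$ if $T^{-1}\int_T^{2T}|f_1-f_2|\,dt\to0$. By \eqref{out}, \eqref{prop} and a diagonal argument, there is a smooth function $\delta(t)$ decreasing to zero so slowly that $|\delta'|\le\delta/(2t)$ and
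\begin{equation}\label{diag}
\|U-U_0\|_{L^2(\Omega_{\delta(t)})}\to0,\qquad\|\T\rho\|^2_{L^2(t\Omega_{\delta(t)/4})}+\|P\psi\|^2_{L^2(t(\Omega_{\delta(t)}\setminus\Omega_1))}\approx0.
\end{equation}
We set $\ell(t)=t\delta(t)$. Point (1) follows from \eqref{nu}, \eqref{free} and \eqref{diag}.

We claim that, for every small fixed $r>0$,
\begin{equation}\label{split}
\|P\psi\|^2_{L^2(tD_r(v_k))}\approx A(u_k),\qquad\int_{tD_r(v_k)}\tr\sigma\,dx\approx\frac32B(u_k),\qquad B(\psi)\approx\sum_kB(u_k).
\end{equation}
The function $e^{iv_k\cdot x}\nabla u_k-\zeta((x-tv_k)/\ell)P\psi$ has $L^2$ norm $O(\delta+\ell^{-1})$. So the first relation follows from \eqref{diag} and \eqref{Lambda}. For the other two let $\rho_k=|\psi_k|^2$ and $O_k=D_{\ell/2}(tv_k)$. By \eqref{loc} and \eqref{diag},
\begin{equation}\label{fields}
\|\T(\rho-\rho_k)\|_{L^2(O_k)}\le C\ell^{-3/2},\qquad\|\T\rho_k\|^2_{L^2(\R^3\setminus O_k)}\approx0.
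\end{equation}
Also $\|\T\rho\|_2+\|\T\rho_k\|_2\le C\|\psi\|_4^2\le C(1+A)$. As $\sigma$ is quadratic, we deduce that
$$\int_{O_k}\tr\sigma(\rho)\approx\int_{O_k}\tr\sigma(\rho_k)\approx\int_{\R^3}\tr\sigma(\rho_k)=\frac32B(u_k).$$
The integral of $|\sigma(\rho)|$ outside $\bigcup_kO_k$ is $\approx0$ by \eqref{diag}. This proves \eqref{split}.

Now take $\Phi(y)=\frac12|y-v_k|^2\zeta((y-v_k)/r)$ in \eqref{Graf}. By \eqref{out}, \eqref{prop} and \eqref{split} we have $tG_\Phi'\approx Q(u_k)$. On the other hand $|G_\Phi|\le Cr(1+A)$, with $C$ independent of $r$. An integration by parts in time gives $|\av{tG_\Phi'}|\le Cr$. Since $r$ is arbitrary,
\begin{equation}\label{poho}
\av{Q(u_k)}\to0.
\end{equation}

\step{6}{Lower bound on the internal energy.}

Fix $k$, and $r$ so small that $D_{4r}(v_k)\cap\Sg=\{v_k\}$ and $\nu(D_{4r}(v_k))<2c_k$. Let
$$Y(t)=\|\psi(t)\|_{L^2(tD_{2r}(v_k))}\|P\psi(t)\|_{L^2(tD_{2r}(v_k))}.$$
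We claim that there is $\varepsilon_1=\varepsilon_1(\lambda_1,\lambda_2)>0$ such that $Y(t)>\varepsilon_1^2$ for all large $t$.

Suppose that $Y(t_0)\le\varepsilon_1^2$ for some $t_0\in[T,2T]$. On the interval $[-1/T,-1/(4T)]$ consider $W=T^{-1/2}U$ and $w=\chi W$, where $\chi=\zeta((\cdot-v_k)/r)$. Below, $o(1)$ refers to $T\to\infty$ and is uniform in $t_0$. By interpolation $\|w(-1/t_0)\|^2_{\dot H^{1/2}}\le2\varepsilon_1^2+o(1)$. We apply \eqref{lin} with
$$F_1=\nabla\chi\cdot\nabla W+\frac12W\Delta\chi,\qquad F_2=T|s|\,\big(\V(|w|^2)+\V((1-\chi^2)|W|^2)\big)w.$$
By Step 2, $\|F_1\|_{L^2L^2}=o(1)$. By \eqref{loc}, and \eqref{ell4} on the annulus $r\le|y-v_k|\le3r$, the second potential in $F_2$ is $o(1)$ in $L^4L^2(D_{2r}(v_k))$. Thus on every subinterval containing $-1/t_0$,
$$\|w\|_{L^8L^4}\le C\varepsilon_1+o(1)+C\big(\|w\|^2_{L^8L^4}+o(1)\big)\|w\|_{L^8L^4},$$
where $C=C(\lambda_1,\lambda_2)$. For $\varepsilon_1$ small and $T$ large, a continuity argument gives
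\begin{equation}\label{absorb}
\int_T^{4T}\|\psi\|^8_{L^4(tD_r(v_k))}dt\le1.
\end{equation}
This implies $\langle|B(u_k)|\rangle_{2T}\le CT^{-1/2}$. Then $\langle A(u_k)\rangle_{2T}=o(1)$ by \eqref{poho}, and $\langle Y^2\rangle_{2T}=o(1)$ by \eqref{split}. So, if $T$ exceeds some fixed $T_0$, we have $Y\le\varepsilon_1^2$ at some time in $[2T,4T]$. By induction \eqref{absorb} holds with $2^mT$ in place of $T$, for all $m\ge0$. This means that $v_k$ is regular, a contradiction. The claim is proved.

With $\gamma_0=\varepsilon_1^4/12$ we obtain
\begin{equation}\label{lower}
\|P\psi(t)\|^2_{L^2(tD_{2r}(v_k))}\ge\frac{6\gamma_0}{c_k}\qquad\mbox{for all large }t.
\end{equation}
Since $E=\frac16A+\frac13Q$, Point (2) follows from \eqref{split}, \eqref{poho} and \eqref{lower}.

\step{7}{Proof of Points (3) and (4).}

Let $\chi_R=\zeta(\cdot/R)$, with $R$ so large that $\Sg\subset D_R$. For $y=x/t$ we have
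$$|\nabla\psi|^2=|P\psi|^2+2y\cdot(j-y\rho)+|y|^2\rho.$$
As $\zeta$ is radial, $\chi_R(y)y=\nabla\Phi(y)$ for some $\Phi\in C_c^\infty$. Then
$$\int\chi_R(y)\,y\cdot(j-y\rho)\,dx=t\frac d{dt}\int\Phi\,d\nu_t.$$
The average of the right hand side tends to zero, by an integration by parts and the convergence of $\nu_t$. Using \eqref{prop} and \eqref{split} we get
\begin{equation}\label{kin}
\Big\langle\int\chi_R(x/t)|\nabla\psi|^2dx\Big\rangle_T=\sum_k\av{A(u_k)}+\int\chi_R|y|^2d\nu+o(1).
\end{equation}
The left hand side is at most $2E(\psi)-\av{B(\psi)}$. By \eqref{split}, letting $T\to\infty$ and then $R\to\infty$,
$$\frac12\int|y|^2d\nu+\limsup_{T\to\infty}\sum_k\av{E(u_k)}\le E(\psi).$$
In view of \eqref{nu}, this shows that $\psi_+\in H^1$ and proves \eqref{energy}.

If $\psi$ scatters, then $\nu$ has no atoms by \eqref{free}, so $N=0$. Conversely let $N=0$, and take $t_m\to\infty$ with $A(t_m)\le\Lambda$. By \eqref{dec} and interpolation, $\psi(t_m)-e^{it_m\Delta/2}\psi_+\to0$ in $\dot H^{1/2}$. Hence the free evolution of $\psi(t_m)$ has small norm in $L^8([t_m,\infty),L^4)$ for large $m$. Applying \eqref{lin} to the Duhamel term, a continuity argument gives $\psi\in L^8([0,\infty),L^4)$. Scattering in $H^1$ then follows from the Strichartz estimates and
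$$\|\V(|\psi|^2)\psi\|_{L^{8/5}W^{1,4/3}}\le C\|\psi\|^2_{L^8L^4}\|\psi\|_{L^{8/3}W^{1,4}}.$$
This ends the proof. \qed

\section{Proof of Theorem \ref{thm:sharp}}

The remainder in \eqref{dec} is now bounded in $H^1$, so it tends to zero in $H^\alpha$ for $\alpha<1$. Fix $k$ and two small numbers $0<\eta<\epsilon$. Let $L$ be large, depending on $\eta$. We cut $[T,2T]$ into intervals of length $L$, ignoring a last shorter one. The symbol $o(1)$ refers to $T\to\infty$ with $L$ fixed.

\step{1}{On most intervals the cluster is close to an exact solution.}

The function $\psi_k$ solves \eqref{GP} up to an error $F_1+F_2$, where $\|F_1\|_2\le C/\ell$ and $F_2=\V(\rho-\rho_k)\psi_k$. By \eqref{diag} and \eqref{fields}, $\|F_2\|^2_{4/3}\approx0$. After discarding intervals of total length $o(T)$, we have
$$\|F_1\|_{L^1(I,L^2)}+\|F_2\|_{L^{8/5}(I,L^{4/3})}=o(1)$$
uniformly on the remaining intervals $I$.

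Let $t_*$ minimize $E(u_k)$ on $I$, and let $\phi$ solve \eqref{GP} with $\phi(t_*)=\psi_k(t_*)$. As long as $\|\phi-\psi_k\|_4\le1$, the conservation laws bound $\phi$ in $H^1$, independently of $L$. The nonlinearity is Lipschitz from bounded sets of $L^4$ to $L^{4/3}$. The Strichartz estimates for the pair $(8/3,4)$, applied on $O(L)$ short subintervals, thus give $\|\phi-\psi_k\|_2=o(1)$. By interpolation $\|\phi-\psi_k\|_4=o(1)$. By continuity, $\phi$ exists and these bounds hold on the whole of $I$.

Let $\tilde\phi=e^{-iv_k\cdot x}\phi$. By Galilean invariance it is a solution up to a time dependent translation and phase. So its energy is constant, and on $I$
\begin{equation}\label{comp}
E(u_k)\ge E(\tilde\phi),\qquad B(u_k)=B(\tilde\phi)+o(1).
\end{equation}
Since $\tilde\phi$ is bounded in $H^1$ independently of $L$, Lemma \ref{lem:vir} allows us to fix $L$ so that
\begin{equation}\label{win}
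\frac1L\int_IQ(\tilde\phi)\,dt\ge-\eta.
\end{equation}
As $Q=2E+\frac12B$, it follows from \eqref{comp} that $L^{-1}\int_IQ(u_k)\,dt\ge-\eta-o(1)$.

\step{2}{Call $I$ low if $\min_IE(u_k)\le\gamma(c_k)-2\epsilon$. There is $\kappa_\epsilon>0$, independent of $\eta$ and $L$, such that $Q(u_k)\ge\kappa_\epsilon A(u_k)$ on low intervals, for large $T$.}

For $u\ne0$ write $\gamma=\gamma(\|u\|_2^2)$ and $b(u)=\max\{-B(u),0\}/(4\gamma)$. If $B(u)<0$, some mass preserving dilation of $u$ has $Q=0$ and energy $\frac2{27}A(u)^3/B(u)^2$, as in \cite{BJ}. This energy is at least $\gamma$. Consequently
\begin{equation}\label{GN}
A\ge6\gamma b^{2/3},\qquad E\ge\gamma\,(3b^{2/3}-2b),\qquad Q\ge(1-b^{1/3})A.
\end{equation}
The mass of $\tilde\phi$ is $c_k+o(1)$, so on a low interval $E(\tilde\phi)\le\gamma-\epsilon$. By \eqref{GN}, $b(\tilde\phi)$ stays at a distance from $1$ which is bounded below in terms of $\epsilon$ and $c_k$. By continuity it stays on one side of $1$. If $b(\tilde\phi)>1$ on $I$, then $A(\tilde\phi)\ge6\gamma$ and $Q(\tilde\phi)=3E-A/2\le-3\epsilon$, which contradicts \eqref{win}. Hence $b(\tilde\phi)$ is uniformly smaller than $1$. By \eqref{comp} the same is true of $b(u_k)$, and the claim follows from \eqref{GN}.

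\step{3}{Conclusion.}

Let $\mathcal L$ be the union of the low intervals. The function $Q(u_k)$ is bounded, and $\vartheta(t/T)$ varies by $o(1)$ on each interval. So Steps 1 and 2 give
$$\av{Q(u_k)}\ge\kappa_\epsilon\av{{\bf 1}_{\mathcal L}A(u_k)}-\eta-o(1).$$
By \eqref{poho}, \eqref{split} and \eqref{lower} this implies $\av{{\bf 1}_{\mathcal L}}\le C_\epsilon\eta+o(1)$. Since $E(u_k)$ is bounded,
$$\liminf_{T\to\infty}\av{E(u_k)}\ge\gamma(c_k)-2\epsilon-C_\epsilon\eta.$$
We let $\eta\to0$ and then $\epsilon\to0$. The first inequality in \eqref{sharp} now follows from \eqref{energy}. Finally
$$N^2\le\sum_kc_k\sum_k\frac1{c_k}\le\frac{ME(\psi)}{\gamma(1)}=\frac{E(\psi)}{\gamma(M)},$$
which is the second one. \qed

\section{Proof of Theorem \ref{thm:var}}

By \eqref{Lambda} we have $\||x|\psi(t)\|_2\le C(1+t)$, so the second moments of $\nu_t$ are bounded. We first show that they converge.

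Let $\Sg\subset D_{R-1}$ and $|\omega|=1$. For large $m$ take a function $\Phi$ of $\omega\cdot y$ which vanishes on $(-\infty,R]$, with ${\bf 1}_{[R+1,m]}\le\Phi''\le{\bf 1}_{[R,m+1]}$ and with fourth derivative bounded uniformly in $m$. By \eqref{Graf} and \eqref{out},
$$G_\Phi(t')\ge G_\Phi(t)-Ct^{-1/2}\qquad\mbox{for }t'\ge t\ge1,$$
where $C$ does not depend on $m$. Now $G_\Phi$ is the derivative of $t\int\Phi\,d\nu_t$, and $\int\Phi\,d\nu_t\to\int\Phi\,d\nu$ because $\Phi$ grows linearly. Hence $G_\Phi(t)\le\int\Phi\,d\nu+Ct^{-1/2}$. Integrating on $[1,t]$ and letting $m\to\infty$ we obtain
$$\int(\omega\cdot y-R-1)_+^2\,d\nu_t\le\int(\omega\cdot y-R)_+^2\,d\nu+Ct^{-1/2}.$$
Since $R$ is arbitrarily large, it follows that $\int|y|^2d\nu_t\to\int|y|^2d\nu$.

Next we use the virial identity $\frac{d^2}{dt^2}\||x|\psi\|_2^2=2Q(\psi)$, see \cite{CMS}. Two integrations by parts in time give $\av{Q(\psi)}\to\int|y|^2d\nu$. By \eqref{split} and \eqref{poho} this means
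\begin{equation}\label{full}
\av{A(\psi)}=\sum_k\av{A(u_k)}+\int|y|^2d\nu+o(1).
\end{equation}
Adding $\av{B(\psi)}=\sum_k\av{B(u_k)}+o(1)$ we get the equality in \eqref{energy}, with a true limit.

Let $\mathcal R$ be the remainder in \eqref{dec}. On $\{|x|<2Rt\}$ we have $|\nabla\mathcal R|\le|P\mathcal R|+2R|\mathcal R|$. On this set the squared $L^2$ norm of $P(\psi-\sum_k\psi_k)$ is $\approx0$, by \eqref{prop} and \eqref{diag}. That of $Pe^{it\Delta/2}\psi_+$ tends to zero, by \eqref{free} applied to $\psi_+$ and $\nabla\psi_+$. On $\{|x|\ge2Rt\}$ we bound $\nabla\psi$ by subtracting \eqref{kin} from \eqref{full}, and the gradient of the free wave by \eqref{free}. Altogether
$$\limsup_{T\to\infty}\av{\|\nabla\mathcal R\|_2^2}\le4\int(1-\chi_R)|y|^2d\nu,$$
and we conclude by letting $R\to\infty$. \qed

\section{Appendix}

We prove Lemma \ref{lem:Hed} by the method of Hedberg \cite{He}. Assume $u\ne0$. Let $f=|u|$ and $\Gamma=(\mathcal M|\nabla f|^{3/2})^{2/3}$, where $\mathcal M$ is the Hardy-Littlewood maximal operator. Since $\mathcal M$ is bounded on $L^{4/3}$, we have $\|\Gamma\|_2^2\le CA(u)$. It is therefore enough to show that
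\begin{equation}\label{point}
|\T\rho(x)|\le C\beta(x)^{1/2}\Gamma(x)\qquad\mbox{for a.e. }x.
\end{equation}
Fix $x$ and let $f_s$ be the mean of $f$ on $D_s(x)$. The Sobolev-Poincar\'e inequality gives
$$s^{-3}\int_{D_s(x)}|f-f_s|^2\le Cs^2\Gamma(x)^2.$$
Summing over dyadic radii, $|f_s-f_r|\le Cr\Gamma(x)$ for $s\le r$. Set $\Theta=\beta(x)^{1/2}r^{-1}+r\Gamma(x)$. Since $f_r\le C\beta(x)^{1/2}r^{-1}$, we get $f_s\le C\Theta$ for all $s\le r$. Hence $\rho(x)\le C\Theta^2$ at Lebesgue points of $f$, and
$$s^{-3}\int_{D_s(x)}|\rho-f_s^2|\le Cs\Gamma(x)\Theta\qquad\mbox{for }s\le r.$$
We split the singular integral in $\T\rho(x)$ into dyadic shells. On a shell of radius $s\le r$ we may subtract the constant $f_s^2$, because the kernel has zero mean on spheres. These shells contribute at most $Cr\Gamma(x)\Theta$. The shells of radius larger than $r$ contribute at most $C\beta(x)r^{-2}$. Thus $|\T\rho(x)|\le C\Theta^2$, and the choice $r^2=\beta(x)^{1/2}/\Gamma(x)$ gives \eqref{point}. \qed

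\begin{thebibliography}{99}

\bibitem{AS} P. Antonelli, C. Sparber, {\it Existence of solitary waves in dipolar quantum gases}, Phys. D 240 (2011).

\bibitem{BF1} J. Bellazzini, L. Forcella, {\it Asymptotic dynamic for dipolar quantum gases below the ground state energy threshold}, J. Funct. Anal. 277 (2019).

\bibitem{BF2} J. Bellazzini, L. Forcella, {\it Dynamical collapse of cylindrical symmetric dipolar Bose-Einstein condensates}, arXiv:2005.02894.

\bibitem{BJ} J. Bellazzini, L. Jeanjean, {\it On dipolar quantum gases in the unstable regime}, SIAM J. Math. Anal. 48 (2016).

\bibitem{BK} M. Ben-Artzi, S. Klainerman, {\it Decay and regularity for the Schr\"odinger equation}, J. Anal. Math. 58 (1992).

\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, {\it Partial regularity of suitable weak solutions of the Navier-Stokes equations}, Comm. Pure Appl. Math. 35 (1982).

\bibitem{CMS} R. Carles, P. Markowich, C. Sparber, {\it On the Gross-Pitaevskii equation for trapped dipolar quantum gases}, Nonlinearity 21 (2008).

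\bibitem{CK} M. Christ, A. Kiselev, {\it Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, {\it Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{De} J. Derezi\'nski, {\it Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. 138 (1993).

\bibitem{DFH} V. D. Dinh, L. Forcella, H. Hajaiej, {\it Mass-energy threshold dynamics for dipolar quantum gases}, Commun. Math. Sci. 20 (2022).

\bibitem{DHR} T. Duyckaerts, J. Holmer, S. Roudenko, {\it Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).

\bibitem{DR} T. Duyckaerts, S. Roudenko, {\it Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. 26 (2010).

\bibitem{Gr} G. M. Graf, {\it Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

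\bibitem{He} L. I. Hedberg, {\it On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).

\bibitem{KT} M. Keel, T. Tao, {\it Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{LS} Baoping Liu, A. Soffer, {\it The large time asymptotic solutions of nonlinear Schr\"odinger type equations}, Appl. Numer. Math. 199 (2024).

\bibitem{LY} Bin Liu, B. Yang, {\it Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.

\bibitem{NS} K. Nakanishi, W. Schlag, {\it Global dynamics above the ground state energy for the cubic NLS equation in 3D}, Calc. Var. Partial Differential Equations 44 (2012).

\bibitem{R} P. Rapha\"el, {\it Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. 134 (2006).

\bibitem{SW} A. Soffer, X. Wu, {\it On the large time asymptotics of Schr\"odinger type equations with general data}, arXiv:2203.00724.

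\bibitem{T1} T. Tao, {\it On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004).

\bibitem{T2} T. Tao, {\it A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{Y} B. Yang, {\it Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\end{thebibliography}

\end{document}
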